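# An explicit semistable model for every curve, and stable reduction in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a curve $X$ with a map $t:X\to\mathbb P^1$ we attach one polynomial $Q(T,U,Z)$, computed by linear algebra and two resultants. We show that $Q$ explicitly determines a semistable model of $X$ and a field of definition for it. There is no condition on the residue characteristic or on the degree or monodromy of $t$. We deduce that the stable reduction of any curve over a number field, presented by Galois orbits, can be computed in time polynomial in the degree, the logarithmic height and $\log p$. The same holds for the conductor exponent.

## 1. Introduction

Let $K$ be a complete discretely valued field with perfect residue field of characteristic $p\ge0$. Let $X/K$ be a smooth projective geometrically connected curve of genus $g\ge2$. Schwegele, Stern and Wewers [SSW, Problem 1] pose the following problem.

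> Given $X$ explicitly, compute an extension $L/K$, a semistable model of $X_L$, and the action of $\operatorname{Gal}(L/K)$ on its special fibre.

### Previous results

The general method implicit in [DM] adjoins the $\ell$-torsion of the Jacobian, a scheme of degree $\ell^{2g}$, and then resolves singularities. A different proof of semistable reduction, in an algorithmic spirit, is given in [AW]. More direct solutions are known in the following cases.

* Covers of $\mathbb P^1$ whose monodromy group has order prime to $p$. Here one normalizes the model of the line that separates the branch points; see [BW, Hel].
* Covers of degree $p$. Lehr and Matignon [LM] introduced a *monodromy polynomial* for cyclic covers with equidistant branch locus. Ossen [Oss] treats general covers of degree $p$, and [FY, GP] treat hyperelliptic curves at $p=2$.
* Equations that are nondegenerate for their Newton polygon [Dok].
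* Smooth plane quartics whose stable reduction is not hyperelliptic [SSW, Wew].

Quartics with hyperelliptic reduction at $p=2$ are left open in [SSW]. Non-hyperelliptic curves in small residue characteristic are described as an open problem in [SW]. Wild conductor exponents have a formula when $p>\deg t$ [Spe], and have been computed from 3-torsion for plane quartics [LR]. I know of no earlier general algorithm, for the reduction or the conductor, whose cost is polynomial in the degree of the curve.

### The construction

Fix a nonconstant $t\in K(X)$. For a function $\phi$ on a curve, we write $\phi$ and $\phi'$ for its pullbacks to the square of the curve along the first and second projections.

**Definition.** A *kernel* is a nonzero function $f\in K(X\times X)$ such that, over $\bar K$:

1. every polar component of $f$ is the diagonal or a fibre $\{x\}\times X$;
2. $f$ vanishes along $X\times\{o\}$ for some point $o$.

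Kernels exist by Riemann–Roch over the field $K(X)$. Choose a kernel $f$ and a nonzero polynomial
$$Q=\sum_{i,j}q_{ij}(T)\,U^iZ^j\in K[T,U,Z]\qquad\text{with}\qquad Q(t,\ t'-t,\ f)=0 .$$
The *monodromy polynomial* $M(T)$ is the product of the nonzero $q_{ij}$. Let $A\subset\bar K$ be a finite nonempty set containing its roots.

For $a\in A$ write
$$Q(a+S,\ SU,\ Z)=\sum_{l,j}\kappa_{lj}(U)\,S^lZ^j,$$
and let $\|\kappa_{lj}\|$ be the largest absolute value of a coefficient of $\kappa_{lj}$. Call $r>0$ *critical for $a$* if, for some $\rho>0$, the pairs $(l,j)$ maximizing $\|\kappa_{lj}\|r^l\rho^j$ are not collinear. There are finitely many critical radii, and they lie in $|\bar K^\times|$.

Write $\zeta_{a,r}$ for the closed disc $|T-a|\le r$. Let $\mathcal V$ be any finite nonempty set of discs $\zeta_{a,r}$, with $a\in A$ and $r\in|\bar K^\times|$, that contains

* $\zeta_{a,|a-a'|}$ for all distinct $a,a'\in A$, and
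* $\zeta_{a,r}$ whenever $r$ is critical for $a$.

In each $\zeta_{a,r}\in\mathcal V$ choose two points of $\bar K$ at distance at least $r$ from each other and from every point of $A$. Let $B$ be the set of all chosen points.

**Theorem A.**

1. *Let $L/K$ be a finite extension over which all points of $t^{-1}(B)$ are rational. Let $\mathcal P$ be the stable marked model of $(\mathbb P^1_L,\,B\cup\{\infty\})$. Then the normalization of $\mathcal P$ in $L(X)$ is a semistable model of $X_L$. If $L/K$ is Galois and $\mathcal V$ is Galois-stable, then $\operatorname{Gal}(L/K)$ acts on this model.*
2. *Suppose $X$ is birational to $F(t,y)=0$, where $F$ has total degree $n$ and is monic and separable of degree $n$ in $y$. Then one can take $\deg Q=O(n^7)$ and $\deg M=O(n^{13})$.*

So the recipe of the tame case works for every cover, with $B$ in place of the branch locus. The polynomial $Q$ does not depend on the valuation. Over a number field, one $Q$ serves all primes.

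**Theorem B.** *There is a Las Vegas algorithm with the following specification. Its input is a number field $K_0$, a prime $\mathfrak p\mid p$ with completion $K$, and an absolutely irreducible $F\in K_0[T,Y]$, written densely, defining a curve $X$ of geometric genus at least $2$. In expected time polynomial in the bit size of the input, it computes:*

1. *the Galois orbits of components of the geometric special fibre of a Galois-equivariant semistable model, with their sizes, and for one component in each orbit an equation and the action of its stabilizer;*
2. *the Galois orbits of nodes, with their sizes, and for one node in each orbit its thickness and the two points glued there;*
3. *the Galois quotient of the dual graph of the stable reduction, with genera, thicknesses and orbit sizes;*
4. *the conductor exponent of the Jacobian at $\mathfrak p$.*

*In time polynomial in the input size and $p$, it also computes the local $L$-factor. Randomness is used only to factor polynomials over finite fields.*

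The output is organized by orbits because the minimal extension giving semistable reduction can have degree exponential in $g$. For fixed degree this issue disappears.

**Corollary C.** *For plane curves of fixed degree over number fields, the extension $L$, the model of Theorem A, and its special fibre with the action of $\operatorname{Gal}(L/K)$ can be computed in expected polynomial time. This includes all smooth plane quartics at $p=2$.*

Here the model is presented, as usual, as the normalization of an explicit model of the line. I have not optimized the exponents or implemented the algorithm.

### The idea

Over a disc containing no root of $M$, all $q_{ij}$ reduce to constants. On a component $C$ above this disc, the reduction of $f$ is therefore algebraically dependent on $\bar s'-\bar s$, where $s$ is a coordinate on the disc. It also keeps its pole on the diagonal. This forces the diagonal of $C\times C$ to have self-intersection $2$, so $C$ is rational.

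Expanding a cover at a generic point is an idea taken from [LM] and [Oss]. The translation symmetry used here is related to Temkin's theorem that a cover is radial outside some skeleton [Tem]. The proofs use the semistable reduction theorem and do not reprove it.

## 2. Standard facts

Let $\mathbb K$ be the completed algebraic closure of $K$, with residue field $k$. We work on the Berkovich curve $X^{\rm an}$ over $\mathbb K$, and regard $\zeta_{a,r}$ as a point of the Berkovich line. Facts (F1)–(F3) hold over any complete algebraically closed nontrivially valued field; see [BPR, ABBR].

**(F1)** A point $\xi$ of type 2 has a smooth projective residue curve $C_\xi/k$, whose closed points are the directions at $\xi$. If $|\phi|_\xi=1$, the slope of $\log|\phi|$ in the direction $P$ is $-\operatorname{ord}_P\bar\phi$. All slopes are integers of absolute value at most $\deg\phi$. The function $\log|\phi|$ is convex along an annulus without poles, and constant on a disc without zeros or poles.

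**(F2)** A nonconstant $\phi:X^{\rm an}\to\mathbb P^{1,\rm an}$ preserves types, is piecewise linear with nonzero slopes on segments, and is surjective on directions at each point. Each connected component of the preimage of a disc or annulus maps onto it. Put $s=(\phi-b)/c$. At a point $\xi$ above $\zeta_{b,|c|}$ the map on directions is $\bar s:C_\xi\to\mathbb P^1_k$, and lengths are multiplied by its local multiplicities. The degrees of these maps $\bar s$ add up to $\deg\phi$.

**(F3)** A *semistable vertex set* is a finite set of type 2 points whose complement is a disjoint union of open discs and finitely many open annuli. These sets correspond to semistable models. The annuli correspond to the nodes and give the edges of the skeleton, with length equal to thickness. Every finite nonempty set of type 2 points lies in a semistable vertex set whose additional vertices all have positive genus or valence at least 3.

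**(F4)** For $L/K$ finite, $X_L$ has a stable model if and only if the inertia group of $L$ acts trivially on the stable reduction [DM], [Liu, Theorem 10.4.44]. A normal model is determined by the valuations of the components of its special fibre. For a normalization in a finite extension, these are the extensions of the original valuations [Oss, §1.2].

## 3. Reducing a kernel

Zeros and poles are counted without multiplicity in this section.

**Lemma 1.** *Let $h$ be a rational function with exactly one pole $x$.*

*(a) Every set $\{|h|>\rho\}$, $\rho>0$, is connected.*

*(b) Let $\xi$ be of type 2, with $|h|_\xi=1$. Suppose the component $D$ of $X^{\rm an}\setminus\{\xi\}$ containing $x$ is an open disc, and $h$ has a zero outside $D$. Then $\bar h\in k(C_\xi)$ has exactly one pole, the direction of $D$. At every other type 2 point outside $D$, we have $|h|\le1$ and the reduction of $h$ is constant.*

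*Proof.* By (F2), each component of $\{|h|>\rho\}$ contains a pole. This proves (a).

The connected set $\{|h|>|h|_\xi\}$ contains $x$ and misses $\xi$, so it lies in $D$. By (F1), a reduction of $h$ has no pole in a direction along which $|h|\le1$. It remains to show that $\bar h$ is nonconstant on $C_\xi$. Otherwise $|h-c|_\xi<1$ for some constant $c$ with $|c|=1$. The same argument applied to $h-c$ gives $|h-c|<1$ outside $D$. This is false at the zero of $h$. ∎

Fix a type 2 point $\xi$ and put $C=C_\xi$. Choose a semistable model $\mathcal X$ over $\mathbb K^\circ$ having $\xi$ as a vertex. The scheme $\mathcal X\times\mathcal X$ is smooth at the generic point of $C\times C$. Its local ring there defines an absolute value on $\mathbb K(X\times X)$, with value group $|\mathbb K^\times|$ and residue field $k(C\times C)$. It restricts to $\xi$ on both factors.

Choose $\gamma\in\mathbb K$ with $|\gamma|=|f|$, and let $\bar f$ be the reduction of $f/\gamma$. Let $\Delta\subset C\times C$ be the diagonal. We say that $\varphi\in k(C\times C)$ has *property* $(*)$ if it has a pole along $\Delta$ and all its other polar components are fibres $\{P\}\times C$.

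**Lemma 2.** *The function $\bar f$ has property $(*)$.*

*Proof.* Let $\Omega$ be the completed algebraic closure of the completion of $\mathbb K(X)$ at $\xi$, with residue field $\tilde\Omega$. Let $x\in X(\Omega)$ be the tautological point. It specializes to the point $\bar x\in C(\tilde\Omega)$ given by the generic point of $C$. This is a smooth point of the base change of $\mathcal X$. Its residue disc does not contain $o$, since $o$ specializes to a $k$-point.

The nonzero function $f(x,\cdot)\in\Omega(X)$ vanishes at $o$ and is regular away from $x$. By Lemma 1 over $\Omega$, its reduction on $C_{\tilde\Omega}$ has exactly one pole, namely $\bar x$. This reduction is the restriction of $\bar f$ to the geometric generic fibre of the first projection, and $\bar x$ is the point of $\Delta$ on that fibre. ∎

**Lemma 3.** *Let $z\in k(C)$ be nonconstant, and let $\mu=z'-z$ or $\mu=z'/z-1$. Suppose some $\varphi$ with property $(*)$ is algebraic over $k(\mu)$. Then $C$ has genus $0$ and $z$ has exactly one pole. In the second case $z$ also has exactly one zero.*

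*Proof.* Let $\Lambda$ be the smooth projective curve with function field $k(\mu,\varphi)$, and consider the rational map $C\times C\dashrightarrow\Lambda$. The function $\mu$ is indeterminate at $(P,P')$ whenever $P$ and $P'$ are poles of $z$. In the second case the same holds when both are zeros. So the map to $\Lambda$ is undefined at these points. A rational map from a smooth surface to a curve of positive genus is a morphism, so $\Lambda\cong\mathbb P^1$.

The valuation $\operatorname{ord}_\Delta$ is nontrivial on $k(\Lambda)$. Its centre $\lambda_0$ is a zero of $\mu$ and a pole of $\varphi$. Choose a coordinate $w$ on $\Lambda$ with its zero at $\lambda_0$ and its pole at a pole of $\mu$.

On $C\times C$, every zero component of $w$ is a zero component of $\mu$ and a polar component of $\varphi$. Since $\mu$ vanishes along no fibre, it is $\Delta$. Every polar component of $w$ is a polar component of $\mu$, hence a fibre of one of the projections. Thus
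$$\operatorname{div}w=m\Delta-D_1\times C-C\times D_2,\qquad m>0 .$$
Intersecting with fibres gives $\deg D_1=\deg D_2=m$. Intersecting with $\Delta$ then gives $m(2-2g(C))=2m$, so $g(C)=0$.

Finally, every point of indeterminacy of $w$ lies on its zero divisor. So each of the points $(P,P')$ above has $P=P'$. ∎

Let $\mathcal T$ be the tree spanned by $A\cup\{\infty\}$. A point $\zeta_{b,r}$ lies in $\mathcal T$ exactly when its disc meets $A$.

**Proposition 4.** *Let $\xi$ be of type 2, with $t(\xi)=\zeta_{b,r}$. Choose $c$ with $|c|=r$ and put $s=(t-b)/c$.*

*(a) If $t(\xi)\notin\mathcal T$, then $C_\xi$ has genus $0$ and $\bar s$ has exactly one pole.*

*(b) If $b\in A$ and $r$ is not critical for $b$, then $C_\xi$ has genus $0$, and $\bar s$ has exactly one pole and exactly one zero.*

*(c) Suppose the open disc $|T-b|<r$ misses $A$, and $\bar s(P)=0$. Then $\Delta$ is the only irreducible component of $\{\bar s'=\bar s\}\subset C_\xi\times C_\xi$ through $(P,P)$.*

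*Proof.* Suppose first that the open disc misses $A$. Each nonzero $q_{ij}$ satisfies $q_{ij}(b+cS)=q_{ij}(b)\,q^*_{ij}(S)$, where
$$q^*_{ij}(S)=\prod_a\Bigl(1-\frac{cS}{a-b}\Bigr),$$
the product being over its roots with multiplicity. This polynomial has integral coefficients and constant term $1$. Divide the identity $Q(t,t'-t,f)=0$ by the largest of the constants $q_{ij}(b)c^i\gamma^j$ and reduce. With $\mu=\bar s'-\bar s$ we obtain
$$\sum_{i,j}\epsilon_{ij}\,\bar q^*_{ij}(\bar s)\,\mu^i\bar f^{\,j}=0,\qquad \epsilon_{ij}\in k\text{ not all zero}.\tag{1}$$

(a) The closed disc misses $A$, so every $\bar q^*_{ij}$ equals $1$. As $\mu$ is nonconstant, (1) shows that $\bar f$ is algebraic over $k(\mu)$. Apply Lemmas 2 and 3.

(c) On $\{P\}\times C$, each $\bar q^*_{ij}(\bar s)$ equals $1$ and $\mu$ is nonconstant. So the leading coefficient of (1), as a polynomial in $\bar f$, is a unit along this fibre. Hence $\bar f$ has no pole along it.

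Choose coprime $i_0,j_0>0$ such that $\psi=\mu^{i_0}\bar f^{\,j_0}$ has order $0$ along $\Delta$. No polar component of $\psi$ passes through $(P,P)$, so $\psi$ is regular there.

Consider the terms of (1) of least order along $\Delta$. Their monomials $\mu^i\bar f^{\,j}$ differ by powers of $\psi$. Divide by the one with smallest $j$ and restrict to $\Delta$. This gives a polynomial equation for $\psi|_\Delta$ whose coefficients are regular at $P$ and whose constant term is nonzero at $P$. Hence $\psi(P,P)\ne0$.

Any other zero component of $\mu$ is not a fibre, so by $(*)$ it is not a polar component of $\bar f$. Therefore $\psi$ vanishes along it, and it misses $(P,P)$.

(b) Now put $\mu=\bar s'/\bar s-1$, and use the expansion of $Q(b+S,SU,Z)$ with $S=cs$ and $U=s'/s-1$. Since $\mu$ is nonconstant, the term of index $(l,j)$ has absolute value $\|\kappa_{lj}\|r^l|\gamma|^j$. Reduction gives
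$$\sum\bar\kappa_{lj}(\mu)\,\bar s^{\,l}\bar f^{\,j}=0,$$
where the sum is over the maximizing pairs and the $\bar\kappa_{lj}\in k[U]$ are nonzero. There are at least two such pairs, and by hypothesis they lie on a line.

Let $(l_0,j_0)$ be a primitive direction of this line, with $j_0\ge0$. Then $\varphi=\bar s^{\,l_0}\bar f^{\,j_0}$ is algebraic over $k(\mu)$. We have $j_0>0$, because $\bar s$ and $\mu$ are algebraically independent. So $\varphi$ has property $(*)$, and Lemma 3 applies. ∎

## 4. Proof of Theorem A(1)

**Proposition 5.** *The set $W=t^{-1}(\mathcal V)$ is a semistable vertex set. Its annuli are exactly the components of the preimages of the annuli of $\mathcal V$.*

*Proof.* Enlarge $W$ to a semistable vertex set $W'$ as in (F3), with skeleton $\Sigma$.

We first show $t(\Sigma)\subset\mathcal T$. Otherwise choose $\xi\in\Sigma$ for which the distance from $t(\xi)$ to $\mathcal T$ is maximal. Every direction of $\Sigma$ at $\xi$ must map to the direction pointing to $\mathcal T$, which is the direction of $\infty$. At a type 3 point of $\Sigma$, both directions lie in $\Sigma$ and have different images. So $\xi$ has type 2. By Proposition 4(a), it has genus $0$ and valence at most $1$. It is therefore a vertex, and it is not in $W$. This contradicts the choice of $W'$.

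Now let $\xi\in\Sigma\setminus W$ be of type 2. Then $t(\xi)=\zeta_{a,r}\notin\mathcal V$ for some $a\in A$. So $r$ is not critical for $a$, and $\mathcal T$ has just two directions at $t(\xi)$, those of $a$ and $\infty$. By Proposition 4(b), $\xi$ has genus $0$ and exactly one direction above each of them. Hence $\xi\notin W'$, which proves $W'=W$.

The same statement shows that $t$ does not fold any edge. So each edge maps onto a segment joining adjacent points of $\mathcal V$. Conversely, a disc in $X^{\rm an}\setminus W$ has only one boundary point, so it cannot map onto an annulus of $\mathcal V$, which has two. ∎

It remains to descend to $L$. Let $\xi\in W$, let $b_1,b_2\in B$ be the points chosen for $t(\xi)$, and put $s=(t-b_1)/(b_2-b_1)\in L(X)$. Choose $P_1,P_2\in C_\xi$ with $\bar s(P_1)=0$ and $\bar s(P_2)=1$. By Proposition 5 these directions are open discs attached at $\xi$. By (F2) they contain points $x_{\xi,1},x_{\xi,2}\in X(L)$ above $b_1,b_2$.

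Let $\sigma$ be an element of the inertia group of $L$. It fixes $t(\xi)=\zeta_{b_1,|b_2-b_1|}$ for every $\xi \in W$, so it preserves $W$. It fixes $x_{\xi,1}$, so it fixes $\xi$ and $P_1$. The induced automorphism of $C_\xi$ also fixes $\bar s$. Its graph is therefore a component of $\{\bar s'=\bar s\}$ through $(P_1,P_1)$. By Proposition 4(c), the automorphism is trivial.

By (F4), $X_L$ has a stable model. The morphism forgetting markings between moduli stacks of stable curves is proper and representable. So $X_L$, marked with all the points $x_{\xi,i}$, has a stable marked model $\mathcal X$ over $\mathcal O_L$.

Over $\mathbb K$, the model with vertex set $W$ is stable for this marking. Indeed, the marked points lie in distinct residue discs, and every rational component carries two of them and a node. By uniqueness, $\mathcal X$ has vertex set $W$. In the same way, $\mathcal P$ has vertex set $\mathcal V$. By (F4), $\mathcal X$ is the normalization of $\mathcal P$, and it is Galois-equivariant when $\mathcal V$ is Galois-stable. ∎

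## 5. An explicit kernel: proof of Theorem A(2)

Let $F$ be as in Theorem A(2), and put $N=\binom n2+1$. The plane curve may be singular.

Let $x=(b,y_0)$ be a point over an extension field, where $b$ is not a root of $\operatorname{disc}_YF$. Factor
$$F(b+U,Y)=(Y-\eta(U))\,F_1(U,Y),\qquad \eta(0)=y_0,$$
in power series in $U$. For a polynomial $w(U)$ of degree less than $N$, let $H(U,Y)$ be the truncation of $wF_1$ modulo $U^N$.

We require that $H$ have total degree less than $N$. This imposes $\sum_{j<n}j=N-1$ linear conditions on the $N$ coefficients of $w$. Let $w$ be the unique monic solution of least degree, and put
$$h_x=\frac{H(t-b,\,y)}{(t-b)^N}.$$

**Lemma 6.** *The function $h_x$ is nonzero. Its only pole is $x$, of order at most $N$. The function $t\,h_x$ is regular at the poles of $t$.*

*Proof.* The polynomial $H$ has degree $n-1$ in $Y$, with leading coefficient $w$, so $h_x\ne0$. At the poles of $t$ the function $y/t$ is regular, and $\deg H<N$ gives the last claim. Elsewhere $y$ is regular, so any pole lies above $b$. At a point above $b$ other than $x$, the function $t-b$ is a uniformizer and $F_1(t-b,y)=0$ in the completed local ring. So the numerator vanishes there to order at least $N$. ∎

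Take for $x$ the generic point $(t,y)$. By Lemma 6, every nonzero $K(X)$-multiple of $h_x$ is a kernel.

To bound degrees, substitute $U=F_Y^2U_1$ and $Y=y+F_YY_1$ in $F(t+U,Y)$, where $F_Y=\partial_YF(t,y)$. After division by $F_Y^2$, the coefficient of $Y_1$ is $1$, and the coefficient of $U_1^iY_1^j$ is a polynomial in $t,y$ of degree at most $n(2i+j-1)$. Solving recursively shows that $F_Y^{2N}F_1\bmod U^N$ has polynomial coefficients of degree $O(nN)$.

By Cramer's rule, a nonzero multiple $\tilde H(t,y;U,Y)$ of $H$ has polynomial coefficients of degree $O(nN^2)=O(n^5)$. Put
$$Q=\operatorname{Res}_{Y_0}\Bigl(F(T,Y_0),\ \operatorname{Res}_{Y}\bigl(F(T+U,Y),\ U^NZ-\tilde H(T,Y_0;U,Y)\bigr)\Bigr).$$
This vanishes at $(t,t'-t,f)$ for the kernel $f=\tilde H(t,y;t'-t,y')/(t'-t)^N$. It is nonzero, since its leading term in $Z$ is $(U^NZ)^{n^2}$. Its degrees in $T,U,Z$ are $O(n^7)$, $O(n^4)$ and $n^2$. Hence $\deg M=O(n^{13})$. ∎

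Over a number field, these formulas involve only truncated power series and determinants of polynomial size in a bounded number of variables. So $Q$ has polynomial bit size and is computed in polynomial time.

Smaller kernels are often available.

**Example (plane quartics).** Let $X$ be a smooth plane quartic with a rational point $o$. Let the tangent line $\ell_x$ cut out $2x+x_1+x_2$. Some conic $c_x$ cuts out a divisor containing $2x_1+2x_2+o$. Then $f(x,\cdot)=c_x/\ell_x^2$ is a kernel.

**Example (hyperelliptic curves).** Let $y^2=\Phi(t)$ with $\deg\Phi=2g+1$ and $\operatorname{char}K\neq2$. Write
$$\Phi(T+U)/\Phi(T)=H^2-\sum_{i=g+1}^{2g+1}A_i(T)U^i,$$
where $H\in1+UK(T)[U]$ has degree at most $g$ in $U$. Then $(y'/y+H)/(t'-t)^{g+1}$ is a kernel. Up to clearing denominators,
$$Q=U^{g+1}Z^2-2HZ+\sum_iA_iU^{i-g-1}.$$
The monodromy polynomial of [LM] for $p=2$ is the numerator of the single coefficient $A_i$ whose index is a power of $2$.

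## 6. The algorithm

Let $G$ be the absolute Galois group of $K$ and $I$ its inertia group. Normalize $v=-\log|\cdot|$ by $v(K^\times)=\mathbb Z$. Choose $\varpi\in K_0$ of polynomial size with $v(\varpi)=1$. After a linear change of variables, $F$ is as in §5.

### 6.1. Subroutines

We use the following standard operations, all of which run in polynomial time given factorization of polynomials over finite fields.

* In number fields: arithmetic, linear algebra, factoring polynomials, primitive elements, and finding the primes above $p$ with their valuations and residue maps [Len, BL].
* Over finite fields: factoring polynomials in a bounded number of variables [AKL], and computing places, divisors and the genus of a function field [Hes, EH].

Call an algebraic number *small* if its minimal polynomial has bit size polynomial in the input size. Up to the action of $G$, a tuple of algebraic numbers in $\bar K$ is described by the number field $E\supset K_0$ that it generates and a prime of $E$ above $\mathfrak p$. The size of its orbit is the local degree.

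We only use tuples of small numbers whose length is bounded by an absolute constant. By factoring, we can therefore list the orbits on a bounded product of such orbits, and compute with a representative of each, in polynomial time.

### 6.2. Sample points

Let $A$ be the set of roots of $M\cdot\operatorname{disc}_YF$. Let $R$ consist of all critical radii and all nonzero distances between points of $A$. Take
$$\mathcal V=\{\zeta_{a,r}:a\in A,\ r\in R\}.$$
This set is $G$-stable. Let $W=t^{-1}(\mathcal V)$, with skeleton $\Sigma$. Enlarge $R$ to $R'$ by dividing each gap between consecutive radii into $4N+2$ equal parts on the logarithmic scale.

The valuation of a nonzero small number has polynomially bounded numerator and denominator. The logarithm of a critical radius solves a $2\times2$ linear system with polynomially bounded integer coefficients, whose right-hand sides are such valuations. So $R'$ is computable in polynomial time, and each of its elements is $|\varpi|^{\nu/\delta}$, in lowest terms, with $|\nu|$ and $\delta$ polynomially bounded.

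Let $m$ be the least integer prime to $p$ with $m>|A|+2N$. A *sample* is a triple $(a,c,x)$ such that:

* $a\in A$, and $c^{m\delta}=\varpi^{m\nu}$ for some $|\varpi|^{\nu/\delta}\in R'$;
* $b=a+c$ has distance at least $|c|$ from every point of $A$;
* $x\in X(\bar K)$ lies above $b$.

We often denote a sample by $x$. The samples form a $G$-set of polynomial size, and their coordinates are small.

At each $\zeta_{a,r}$ with $r\in R'$, the numbers $b$ occupy more than $2N$ directions outside $\mathcal T$. Apply Proposition 5 with $R'$ in place of $R$. It shows that each sample lies in an open disc attached at a point $\xi(x)$ above $\zeta_{a,|c|}$. By (F2), every point above $\zeta_{a,r}$ has samples in more than $2N$ of its attached discs.

### 6.3. Components and the Galois action

Call a sample with $|c|\in R$ a *vertex sample*. For such a sample put $\xi=\xi(x)$, $\zeta=t(\xi)$ and $s=(t-b)/c$.

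By Lemmas 1 and 6, $|h_x|_\xi$ is the maximum of $|h_x|$ on $t^{-1}(\zeta)$. We read it from the Newton polygon at $\zeta$ of the characteristic polynomial of $h_x$ over $\mathbb K(t)$. Write it as $|\varpi|^{\nu/\delta}$ in lowest terms. Append to the sample a root $\gamma$ of $\gamma^\delta=\varpi^\nu$, in all possible ways, and put $h=h_x/\gamma$.

Let $q$ be the inseparable degree of $\bar s$ on $C=C_\xi$.

**Lemma 7.** *We have $k(C)=k(\bar s^{1/q},\bar h)$. One can compute in polynomial time $q$ and the equation relating these generators. Given a function $\phi$ of polynomial size with $|\phi|\le1$ on $t^{-1}(\zeta)$, one can also express $\bar\phi\in k(C)$ in these generators in polynomial time.*

*Proof.* Let $P$ be the only pole of $\bar h$; it satisfies $\bar s(P)=0$. Let $C\to C_1$ correspond to the subfield $k(\bar s,\bar h)$. Each component of $C\times_{C_1}C$ contains a point $(P,P')$. Then $P'$ is a pole of $\bar h$, so $P'=P$. By Proposition 4(c), the component is $\Delta$. Hence $C\to C_1$ is purely inseparable. Since $\bar s^{1/q}$ is a separating element, the first claim follows.

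Compute the norm of $Z-h-Y\phi$ from $\mathbb K(X)$ to $\mathbb K(s)$, and reduce it at $\zeta$. The residue degrees add up to $n$ by (F2), so the result is
$$\prod_{\eta\in t^{-1}(\zeta)}\operatorname{Nm}_{k(C_\eta)/k(\bar s)}\bigl(Z-\bar h-Y\bar\phi\bigr).$$
Each factor is a power of an irreducible polynomial. By Lemma 1, $\bar h$ is constant on $C_\eta$ for $\eta\ne\xi$. So the factor for $\xi$ is the only one that still involves $\bar s$ when $Y=0$, and we find it by factoring. It equals $\Psi(Z^q,Y^q)$, where
$$\Psi(Z,Y)=\prod_\iota\bigl(Z-\iota\bar h^q-Y\iota\bar\phi^q\bigr)$$
and $\iota$ runs over the embeddings of $k(C)$ over $k(\bar s)$. The elements $\iota\bar h$ are distinct. Setting $Y=0$ therefore gives $q$ and the equation. Finally,
$$\bar\phi^q=-\frac{\partial_Y\Psi}{\partial_Z\Psi}(\bar h^q,0),$$
and we take $q$-th roots of the coefficients. ∎

Let $x_1$ be another vertex sample over $\zeta$, with functions $s_1,h_1$. By Lemma 1, $\xi(x_1)=\xi$ if and only if $h_1$ has nonconstant reduction on $C_\xi$. Lemma 7 decides this. If it holds, the lemma also identifies the two presentations of $k(C_\xi)$. Running over the orbits of pairs of vertex samples gives the $G$-orbits on $W$ and their sizes.

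Let $G_x\subset G_\xi$ be the stabilizers of the sample and of $\xi$. The group $G_x$ fixes $\bar s$ and $\bar h$, so it acts on $k(C)$ through the constants. Any $\sigma\in G_\xi$ sends $s,h$ to the corresponding functions of the sample $\sigma x$. The pairs $(x,\sigma x)$ thus give one semilinear automorphism of $k(C)$ for each double coset of $G_x$ in $G_\xi$. This proves Theorem B(1).

### 6.4. Nodes

By Proposition 5, every edge $e$ of $\Sigma$ has a lower end $\xi_0$ above some $\zeta_{a,r_0}$ and an upper end $\xi_1$ above $\zeta_{a,r_1}$, where $r_0<r_1$ are consecutive in $R$.

The edges with lower end $\xi$ correspond to the poles of $\bar s$ on $C_\xi$, except that there are none when $t(\xi)$ is the largest disc of $\mathcal V$. A pole of order $d$ gives an edge of length $\log(r_1/r_0)/d$. So §6.3 already gives the orbits of nodes, their sizes and their thicknesses. It remains to match lower ends with upper ends.

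Let $\mathcal E$ be the annulus of $e$, and let $(a,c,x)$ be a sample with $x\in\mathcal E$. Consider $(t-a)h_x^2$. Its only pole is $x$, its degree is at most $2N$, and it vanishes at all points above $a$ and $\infty$.

Rescale this function by a fractional power of $\varpi$ so that its maximum absolute value over the vertices above $\zeta_{a,r_0}$ and $\zeta_{a,r_1}$ is $1$. Call the result $\psi_x$. Say that $x$ *sees* one of these vertices if $\psi_x$ has nonconstant reduction there. All of this is computable from the sample without knowing $e$.

**Lemma 8.** *(a) We have $|\psi_x|\le1$ outside $\mathcal E$. The sample $x$ sees at least one end of $e$, and no other vertex. At an end that it sees, the only pole of $\bar\psi_x$ is the direction of $e$.*

*(b) There are samples $x_1,x_2\in\mathcal E$ such that $x_1$ sees one end, $x_2$ sees the other, and $|\psi_{x_1}(x_2)|>1$.*

*Proof.* (a) Put $\rho=\max_i|\psi_x|_{\xi_i}$. The set $\{|\psi_x|>\rho\}$ is connected and misses the boundary of $\mathcal E$, so it lies in $\mathcal E$. Hence $\rho=1$. By (F1), the reductions in question can have poles only in the directions of $e$.

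Suppose the reductions at both ends are constants $\bar c_0,\bar c_1$. The same argument gives $|(\psi_x-c_0)(\psi_x-c_1)|<1$ outside $\mathcal E$. So $\psi_x$ maps each connected component of $X^{\rm an}\setminus\mathcal E$ into one residue class. By (F2), the component containing $\xi_0$ contains a point above $a$, and the one containing $\xi_1$ contains a point above $\infty$. Since $\psi_x$ vanishes at these points, $\bar c_0=\bar c_1=0$. This contradicts $\rho=1$.

(b) The radii in $R'$ divide $e$ into $4N+2$ steps of equal length $\varepsilon$. Start with a sample attached at the midpoint, and measure position along $e$ from an end that it sees.

Suppose $x_1$ is attached at position $\theta\ge(2N+1)\varepsilon$ and sees that end. Put $\lambda=\log|\psi_{x_1}|$ on the closed edge. Then $\lambda(0)=0$, the initial slope is at least $1$, and $\lambda$ is convex on $[0,\theta]$. So $\lambda(\theta)\ge\theta$, and
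$$\lambda(\theta+\varepsilon)\ge\theta-2N\varepsilon>0 .$$
By (a), position $\theta+\varepsilon$ is still in the interior of $e$. More than $2N$ discs attached there contain samples, so one of them contains no zero of $\psi_{x_1}$. A sample $x_2$ in that disc has $|\psi_{x_1}(x_2)|>1$.

If $x_2$ sees the other end, we are done. Otherwise it sees the first end, and we repeat with $x_2$ in place of $x_1$. The position increases each time, so the process stops. ∎

Now run over the orbits of quadruples consisting of two non-vertex samples $x_1,x_2$ and two vertex samples. Keep those for which $|\psi_{x_1}(x_2)|>1$, the two vertices are distinct, and they are seen by $x_1$ and $x_2$ respectively. Lemma 7 decides these conditions.

By Lemma 8(a), $x_1$ and $x_2$ then lie in the same annulus, and the poles of $\bar\psi_{x_1}$ and $\bar\psi_{x_2}$ are the two points glued in its node. By Lemma 8(b), every node occurs. This proves Theorem B(2).

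To obtain the stable graph, repeatedly delete vertices of genus $0$ and valence $1$. Then suppress those of genus $0$ and valence $2$, adding lengths. This can be done orbit by orbit, because an end $\xi$ of $e$ meets exactly $|Ge|/|G\xi|$ edges of the orbit $Ge$. A chain reversed by an element of $G$ appears in the quotient folded at its middle vertex, and has twice the folded length. This proves Theorem B(3).

### 6.5. The conductor and the $L$-factor

Let $V=H^1(X_{\bar K},\mathbb Q_\ell)$ with $\ell\ne p$. It has a $G$-stable filtration with graded pieces
$$H^1(\Sigma),\qquad\bigoplus_{\xi\in W}H^1(C_\xi),\qquad H_1(\Sigma)(-1).$$
Moreover, $V^I$ is the space of $I$-invariants in the part formed by the first two pieces [BW, DDM]. The conductor exponent is $\dim V-\dim V^I+\operatorname{Sw}V$.

Choose a vertex $\xi$ in each $G$-orbit, with a vertex sample $x$ generating the number field $E$. Let $\pi\in E$ be a uniformizer, and put $I_x=I\cap G_x$ and $I_\xi=I\cap G_\xi$. For $\sigma\in I_\xi$ define
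$$\alpha(\sigma)=\operatorname{tr}\bigl(\sigma\mid H^1(C_\xi)\bigr),\qquad\beta(\sigma)=\#\{\text{edges with lower end }\xi\text{ fixed by }\sigma\}-1 .$$
Extend both functions by zero to $I$. They are functions on $I/I_x$. Put $\tau=\alpha+2\beta$ and $i(\sigma)=v(\sigma\pi/\pi-1)$.

**Lemma 9.** *With outer sums over the chosen representatives,*
$$\dim V=2+\sum_\xi|G\xi|\,\tau(1),\qquad \dim V^I=1+\sum_\xi\frac{|G\xi|}{[I:I_x]}\sum_{\sigma\in I/I_x}(\alpha+\beta)(\sigma),$$
$$\operatorname{Sw}V=\sum_\xi|G\xi|\sum_{1\ne\sigma\in I/I_x}i(\sigma)\bigl(\tau(1)-\tau(\sigma)\bigr).$$

*Proof.* The group $G$ preserves the upward orientation of the edges. Hence $[H^1(\Sigma)]=1+[\text{edges}]-[\text{vertices}]$ as virtual representations. This and Frobenius reciprocity give the first two formulas.

For the third, work over the maximal unramified extension, and put $d=[I:I_\xi]$. The orbit $G\xi$ contributes $|G\xi|/d$ times the Swan conductor of $\operatorname{Ind}_{I_\xi}^I\tau$. Let $K_1\subset K_2$ be the fixed fields of $I_\xi$ and of the kernel of its action on $C_\xi$. Both lie in the fixed field of $I_x$. Define $i_1,i_2$ like $i$, using uniformizers of $K_1,K_2$. The formula for the conductor of an induced representation [Ser, VI §2] gives
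$$\operatorname{Sw}\operatorname{Ind}\tau=d\,\tau(1)\sum_{1\ne\sigma\in I/I_\xi}i_1(\sigma)\;+\;d\sum_{1\ne\sigma\in\operatorname{Gal}(K_2/K_1)}i_2(\sigma)\bigl(\tau(1)-\tau(\sigma)\bigr).$$

For $\sigma\neq1$ we have $i_j(\sigma)=\sum i(\tilde\sigma)$, summed over the $\tilde\sigma\in I/I_x$ extending $\sigma$. To see this, let $\chi$ be the Eisenstein polynomial of $\pi$ over $K_j$. Then $\prod(\pi-\tilde\sigma\pi)=(\sigma\chi-\chi)(\pi)$, and on the right the constant term has strictly the smallest valuation. Substituting this identity proves the formula. ∎

All terms are computable in polynomial time. An orbit of pairs $(x,\sigma x)$ is given by a number field with a prime and two embeddings of $E$. It comes from inertia exactly when the embeddings agree on residue fields. The number of cosets it represents is its local degree over $E$, and $i,\alpha,\beta$ are constant on these cosets. By the Lefschetz formula, $\alpha(\sigma)$ is $2$ minus the degree of the fixed scheme when $\sigma$ acts nontrivially on $C_\xi$, and it is $2g(C_\xi)$ when $\sigma$ acts trivially. This proves Theorem B(4).

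For the $L$-factor, let $n_\xi$ and $n_e$ be the numbers of $I$-orbits in $G\xi$ and $Ge$. Let $P_\xi$ be the numerator of the zeta function of the global function field $k(C_\xi)^{G_\xi}$. The description of $V^I$ gives
$$\det\bigl(1-T\,\mathrm{Frob}\mid V^I\bigr)=(1-T)\prod_{Ge}(1-T^{n_e})\prod_{G\xi}\frac{P_\xi(T^{n_\xi})}{1-T^{n_\xi}} .$$
Let $\omega$ generate the residue field of $E$. Then $k(C_\xi)^{G_x}=\mathbb F_p(\omega,\bar s^{1/q},\bar h)$, and its subfield $k(C_\xi)^{G_\xi}$ is generated by the coefficients of
$$\prod_{\sigma\in G_\xi/G_x}\bigl(Z-\sigma\omega-Y_1\,\sigma\bar s^{1/q}-Y_2\,\sigma\bar h\bigr).$$
This product has one norm factor for each double coset, so §6.3 computes it in polynomial time. The algorithm of Lauder and Wan [LW], applied to a plane model of this field and corrected at its singular and infinite points, then computes $P_\xi$ in time polynomial in the input size and $p$. This completes the proof of Theorem B. ∎

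*Proof of Corollary C.* The numbers $|A|$, $|R'|$, $m$ and all denominators $\delta$ are bounded in terms of $n$. So is the number of samples. For fixed $n$, the samples together form a bounded tuple of small numbers, and they generate a Galois extension $L/K$. Choose $B$ among their $t$-coordinates, apply Theorem A, and carry out §§6.3–6.4 in this one field. ∎
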